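\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\I}{\mathcal{I}}

\title[Random unitary representations beyond surface groups]{Random Unitary Representations Beyond Surface Groups: The large $n$ limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

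\begin{abstract}
Voiculescu's theorem on Haar unitary matrices describes random unitary representations of free groups, and Magee extended it to surface groups. We extend it to a class of small cancellation groups for which no exact integration formula is available. The class contains random one-relator groups with $r$ generators and a relator of length up to $cr\log^2r$, as well as many lattices in hyperbolic buildings. We prove that Haar matrices in $\SU(n)$ can be conditioned to satisfy the relations, that a non-identity element $\gamma$ then has expected trace $O(n^{1-2\cl(\gamma)})$, and that the resulting random representations converge strongly to the regular representation. The main ingredient is an approximate form of Frobenius's formula, obtained by a method from multiparty communication complexity.
\end{abstract}

\maketitle

\section{Introduction}

Independent Haar unitary matrices of large size behave like the generators of a free group $\mathbf F_r$. In its simplest form this is the following result of \cite{Vo}.

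\begin{thm}[Voiculescu]\label{thm:voi}
If $w\in\mathbf F_r$ is not the identity, then $\int_{\U(n)^r}\Tr(w(g))\,dg=o_w(n)$ as $n\to\infty$.
\end{thm}

In \cite{Ma2}, Magee asked which other infinite groups $\Gamma$ have a natural measure on their unitary representations that obeys such a law. He proved that surface groups do, for the Atiyah--Bott--Goldman measure. His proof depends on the formula of Frobenius for the distribution of a product of commutators, and that formula exists because every generator occurs exactly twice in the relator. For a typical relator it was not even known that the natural measure is finite. \emph{In this paper we prove the analog of Theorem \ref{thm:voi}, together with strong convergence, for a large class of hyperbolic groups that have no Frobenius formula.}

We first describe the measure. Let $X$ be a finite connected $2$-complex with $r$ edges and $m\ge1$ faces, attached along cyclically reduced closed paths $R_1,\dots,R_m$. Put $\Gamma=\pi_1(X)$. Let $G$ be a finite group or a compact Lie group. A point $g\in G^r$ labels the oriented edges of $X$, and is \emph{flat} if $R_i(g)=\id$ for all $i$. Holonomy turns a flat labeling into a homomorphism $\phi_g:\Gamma\to G$. We condition Haar measure on flatness by setting
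\begin{equation}\label{eq:measure}
\m_G=\lim_{\epsilon\to0}\ \mathrm{vol}(B_\epsilon)^{-m}\prod_{i=1}^m\mathbf 1\{R_i(g)\in B_\epsilon\}\,dg,\qquad Z_G=\m_G(G^r),
\end{equation}
where $B_\epsilon$ is the $\epsilon$-ball about $\id$ in a bi-invariant metric.

For finite $G$ this gives the uniform distribution on $\Hom(\Gamma,G)$, and $Z_G=|\Hom(\Gamma,G)|/|G|^{1-\chi(X)}$. For an orientable surface of genus at least two and $G=\SU(n)$, it gives a multiple of the Atiyah--Bott--Goldman measure \cite{Wit,Se}. For general $X$, the quantity $Z_G$ is the partition function of BF theory. It is related to Reidemeister torsion and is often infinite \cite{BN,BS}.

A \emph{position} is one step of one of the paths $R_i$. It \emph{carries} the edge that it traverses, in either direction.

\begin{defn}\label{def:sparse}
The complex $X$ is \emph{sparse} if, for some integer $D\ge9$, the paths $R_i$ can be cut into subpaths, called \emph{blocks}, with the following properties.
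\begin{description}
\item[S1] Every block has length at least $e^{15\sqrt D}$.
\item[S2] Every edge is carried by at most $D$ positions.
\item[S3] For any blocks $a$ and $b$, equal or not, at most $D$ positions of $a$ carry an edge that is also carried by a different position of $b$.
\end{description}
\end{defn}

Here are three sources of examples.
\begin{enumerate}
\item \emph{Random groups.} A presentation with $r$ generators and one uniformly random relator of length $L$, where $r^{1/10}\le L\le10^{-6}r\log^2r$, is sparse with probability tending to one as $r\to\infty$. Many relators are also allowed (Proposition \ref{prop:random}). The range of interest starts near $L=r\log r$. Once $L$ is a large multiple of this, the Whitehead graph of the relator is typically connected without cut vertices, and $\Gamma$ is one-ended.
\item \emph{Polygonal complexes.} Suppose the faces of $X$ are embedded polygons, at most $D$ of them meet along any edge, and two of them share at most $D$ edges. Then $X$ is sparse if every face has at least $e^{15\sqrt D}$ sides. This covers the compact quotients of large injectivity radius of Bourdon's building $I_{p,q}$ \cite{Bo}, for $p$ large in terms of $q$. For $q=2$ these are surfaces. For $q\ge3$ the boundary of $\Gamma$ is the Menger curve.
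\item \emph{Torsion.} By (2) and residual finiteness \cite{Wi,Ag}, a one-relator group $\langle x_1,\dots,x_r\mid u^e\rangle$ with $e$ large in terms of $u$ has a finite-index subgroup that is the fundamental group of a sparse complex.
\end{enumerate}

Let $\zeta_G(s)=\sum_\rho(\dim\rho)^{-s}$, summed over the irreducible representations of $G$. For a surface of genus two, the formulas of Frobenius and Witten say that $Z_G=\zeta_G(2)$. Our first result is an approximate version of this identity.

\begin{thm}\label{thm:volume}
Let $X$ be sparse. There is $A=A(X)$ such that the following holds whenever $G$ is a finite perfect group or a compact connected semisimple Lie group. The limit \eqref{eq:measure} exists as a weak limit of finite measures, and
\[
|Z_G-1|\le A\,\zeta_G(2)^A\,(\zeta_G(2)-1).
\]
\end{thm}

In particular $Z_{\SU(n)}\to1$. For large $n$, let $\phi_n:\Gamma\to\SU(n)$ be the holonomy of a labeling with law $\m_{\SU(n)}/Z_{\SU(n)}$. Let $\cl(\gamma)$ be the least number of commutators with product $\gamma$, or $\infty$ if $\gamma\notin[\Gamma,\Gamma]$. Our analog of Theorem \ref{thm:voi} is the following.

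\begin{thm}\label{thm:main}
Let $X$ be sparse and let $\gamma\in\Gamma$ be different from the identity. As $n\to\infty$,
\[
\E[\Tr\,\phi_n(\gamma)]=O_\gamma\big(n^{1-2\cl(\gamma)}\big),\qquad \E\big[|\Tr\,\phi_n(\gamma)|^2\big]=O_\gamma(1).
\]
If $\cl(\gamma)=\infty$, the first bound means decay faster than every power of $n$.
\end{thm}

\subsection{Non-commutative probability}

Let $\lambda$ be the regular representation of $\Gamma$ on $\ell^2(\Gamma)$. For $z\in\C[\Gamma]$ let $\tau(z)$ be the coefficient of the identity. Theorem \ref{thm:main} implies that $\frac1n\Tr\,\phi_n(z)\to\tau(z)$ in probability. We prove that operator norms converge as well.

\begin{thm}\label{thm:strong}
Let $X$ be sparse. For every $z\in\C[\Gamma]$, we have $\|\phi_n(z)\|\to\|\lambda(z)\|$ in probability as $n\to\infty$.
\end{thm}

For free groups this is the theorem of Collins and Male \cite{CM}. Magee and Thomas \cite{MT} proved that virtually special groups have \emph{some} strongly convergent sequence of unitary representations, and this applies to our groups by \cite{Wi,Ag}. Theorem \ref{thm:strong} says that strong convergence is the typical behavior. Its proof makes no use of cube complexes.

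\subsection{Finite groups and representation varieties}

Since Theorem \ref{thm:volume} is uniform in $G$, it also has algebraic consequences. For surface groups the following statements are known; see Liebeck and Shalev \cite{LS05}.

\begin{cor}\label{cor:finite}
Let $X$ be sparse with one vertex.
\begin{enumerate}
\item As $|G|\to\infty$ through non-abelian finite simple groups, $|\Hom(\Gamma,G)|\sim|G|^{r-m}$, and the proportion of surjective homomorphisms tends to one.
\item For every $n\ge2$ and every algebraically closed field, the variety $\Hom(\Gamma,\mathrm{SL}_n)$ is irreducible of dimension $(r-m)(n^2-1)$.
\end{enumerate}
\end{cor}

\subsection{Related works and further questions}

The closest earlier results concern surfaces. Magee \cite{Ma1,Ma2} proved that expected traces are bounded, and Dahlqvist \cite{Da} proved convergence in probability of normalized traces. The bound in terms of commutator length is due to Magee and Puder \cite{MP} for free groups, and was proposed for surface groups in \cite{Ma2}. Magee, Puder and van Handel \cite{MPvH} proved strong convergence for random permutation representations of surface groups.

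From \cite{Ma1,Ma2} we take the plan of truncating a character expansion, the use of traceless tensors, and the forbidden matchings that they produce. Our passage from traces to norms is the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH}, in the approximate form introduced in \cite{MPvH}.

The new input is Theorem \ref{thm:fourier}, which replaces the Frobenius formula. Estimates of this strength were known for products of many words in disjoint sets of letters, by Larsen, Shalev and Tiep \cite{LST} and by Avni, Glazer and Larsen \cite{AGL}. There the word measure is a convolution, whereas our relators have no such structure. We use instead the cylinder intersection method of Babai, Nisan and Szegedy \cite{BNS}. Gowers and Viola \cite{GV} and Derksen and Viola \cite{DV} applied that method to interleaved products in finite groups. Our Lemma \ref{lem:cube} is in the spirit of their mixing theorems, but it gives a power saving in the dimension of each individual representation.

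Our results do not cover random groups with $r$ fixed and $L\to\infty$, nor surfaces of small genus. The limit $L\ll r\log^2r$ comes from the exponential loss in the number of parties in \cite{BNS}, so passing it seems to need a different idea. It would also be interesting to know whether $\phi_n$ is almost surely faithful for fixed $n$.

\subsection{Overview of paper}

In \S\ref{sec:background} we collect background. In \S\ref{sec:fourier} we prove the Fourier estimate and construct the measure. In \S\ref{sec:integration} we reduce expected traces to integrals over representations of small dimension, and bound these by Euler characteristics of surfaces. Those Euler characteristics are estimated in \S\ref{sec:topology}. The proofs are completed in \S\ref{sec:proofs}.

\subsection{Notation}

Integrals over compact groups use the Haar probability measure. We write $d_\rho$ and $\chi_\rho$ for the dimension and character of $\rho$, and $|w|$ for the length of a word. The notations $f\ll h$ and $f=O(h)$ are synonymous. From \S\ref{sec:fourier} onward the sparse complex $X$ is fixed, and implied constants may depend on it.

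\section{Background}\label{sec:background}

\subsection{Sparse presentations}

Identifying all the vertices of $X$ does not change \eqref{eq:measure} or Definition \ref{def:sparse}. It replaces $\Gamma$ by a free product $\Gamma*\mathbf F$. The inclusion of a free factor preserves commutator length and norms in the regular representation. \emph{We therefore assume from now on that $X$ has one vertex.} Its edges are then generators of $\Gamma$, and the $R_i$ are relators.

\begin{lem}\label{lem:piece}
Let $X$ be sparse. Suppose a word can be read along the cyclic relators in two ways, in either direction, so that each of its letters is read from two different positions. Then its length is at most $3D$.
\end{lem}

\begin{proof}
Otherwise there is such a word of length $3D+1$. By \textbf{S1}, each reading of it crosses at most one boundary between blocks. So the word splits into at most three parts, each lying within a single block in both readings. By \textbf{S3}, each part has length at most $D$, a contradiction.
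\end{proof}

\begin{prop}\label{prop:random}
Let $R_1,\dots,R_m$ be independent uniformly random cyclically reduced words of length $L$ in $r$ generators, where $L\ge r^{1/10}$ and $mL\le10^{-6}r\log^2r$. The presentation complex is sparse with probability tending to one as $r\to\infty$.
\end{prop}

\begin{proof}
A random reduced word fails to be cyclically reduced with probability $O(1/r)$, and $m=o(r)$. So we may use random reduced words instead. Given all earlier letters, a position carries any specified generator with probability at most $2/r$.

Put $D=\lfloor(\log r/150)^2\rfloor$ and $M=\lceil r^{1/10}\rceil$. Cut the relators into blocks with lengths in $[M,2M)$. Then \textbf{S1} holds. For large $r$, a given generator occurs at least $D$ times with probability at most $(2emL/rD)^D\le2^{-D}$. As $r2^{-D}\to0$, this gives \textbf{S2}.

In a given pair of blocks, call a position a repeat if its generator has already occurred in those blocks. The probability of three or more repeats is at most $(4M)^3(8M/r)^3\ll r^{-12/5}$. There are at most $r^2$ pairs of blocks. So with probability tending to one every pair has at most two repeats. These involve at most four positions, which gives \textbf{S3}.
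\end{proof}

\subsection{Zeta functions}\label{sub:zeta}

We use three known facts. First, $\zeta_G(2)<\infty$ for compact connected semisimple $G$, and $\zeta_{\SU(n)}(s)<\infty$ for $s>2/n$ \cite{LL}. Second, $\zeta_{\SU(n)}(s)\to1$ as $n\to\infty$ for each $s>0$ \cite{GLM}. Third, $\zeta_G(2)\to1$ as $|G|\to\infty$ through finite quasisimple groups \cite[Thm.~1.1]{LS05}.

\subsection{Representation theory of $\U(n)$ and $\SU(n)$}\label{sub:reps}

Let $\mu\vdash k$ and $\nu\vdash\ell$ be Young diagrams, with $n\ge k+\ell$. Let $W^{\mu,\nu}$ be the irreducible representation of $\U(n)$ with highest weight $(\mu_1,\mu_2,\dots,0,\dots,-\nu_2,-\nu_1)$, and let $s_{\mu,\nu}$ be its character. Put
\[
\mathcal T^{k,\ell}=(\C^n)^{\otimes k}\otimes((\C^n)^\vee)^{\otimes\ell}.
\]
Let $\q$ be the orthogonal projection of $\mathcal T^{k,\ell}$ onto the common kernel of the $k\ell$ contractions of a vector factor with a dual factor. We need two results of Koike \cite{Ko}.
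\begin{itemize}
\item As a representation of $\U(n)\times S_k\times S_\ell$, the range of $\q$ is $\bigoplus_{\mu\vdash k,\nu\vdash\ell}W^{\mu,\nu}\otimes V^\mu\otimes V^\nu$. Here $V^\mu$ and $V^\nu$ are the irreducible representations of the symmetric groups.
\item The character $s_{\mu,\nu}(h)$ is a linear combination, with coefficients independent of $n$, of products $\prod_j\Tr(h^{e_j})$ with $e_j\neq0$ and $\sum_j|e_j|\le k+\ell$.
\end{itemize}

An irreducible representation of $\SU(n)$ has \emph{level at most $K$} if it is the restriction of some $W^{\mu,\nu}$ with $|\mu|+|\nu|\le K$. For $n>2K$ these restrictions are pairwise inequivalent.

\begin{lem}\label{lem:dimension}
Let $K\ge1$ and $n\ge\max(16,K^4)$. An irreducible representation of $\SU(n)$ that does not have level at most $K$ has dimension at least $n^{K/4}$.
\end{lem}

\begin{proof}
Let $a_1,\dots,a_{n-1}$ be the coordinates of the highest weight in the basis of fundamental weights. The hypothesis gives $\sum_ia_i\min(i,n-i)>K$. After dualizing if necessary, we have $\sum_{i\le n/2}ia_i>K/2$. By Weyl's formula the dimension is increasing in each $a_i$. So we may set $a_i=0$ for $i>n/2$, and consider the Young diagram with $a_i$ columns of height $i$.

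If some column has height $i>K/2$, the dimension is at least $\binom ni\ge(n/K)^{K/2}$. Otherwise, delete columns until the number of boxes lies in $(K/2,K]$. The hook-content formula then gives dimension at least $((n-K)/K)^{K/2}$. Both bounds are at least $n^{K/4}$.
\end{proof}

\subsection{The Weingarten calculus}\label{sub:wg}

Consider $h$ indices of one sign and $h$ of the opposite sign. A \emph{matching} $\sigma$ is a bijection between the two sets. Let $\delta_\sigma$ be the tensor whose entry is $1$ when matched indices are equal, and $0$ otherwise. Let $\dist(\sigma,\sigma')$ be the least number of transpositions with product $\sigma^{-1}\sigma'$. This is a metric. The union of two matchings consists of $h-\dist(\sigma,\sigma')$ loops, so
\begin{equation}\label{eq:gram}
\langle\delta_\sigma,\delta_{\sigma'}\rangle=n^{h-\dist(\sigma,\sigma')}.
\end{equation}

Collins and \'Sniady \cite{CS} proved that for $n\ge h$,
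\begin{equation}\label{eq:wg}
\int_{\U(n)}\prod_{p=1}^hu_{i_pj_p}\overline{u_{i'_pj'_p}}\,du=\sum_{\sigma,\sigma'}\delta_\sigma(i,i')\,\delta_{\sigma'}(j,j')\,\mathrm{Wg}(\sigma,\sigma'),
\end{equation}
where $\mathrm{Wg}(\sigma,\sigma')\ll_hn^{-h-\dist(\sigma,\sigma')}$. Moreover, $\mathrm{Wg}(\sigma,\sigma')$ is a linear combination, with coefficients independent of $n$, of reciprocals of products of $h$ factors $n+c$, where the $c$ are integers with $|c|<h$. A monomial of different degrees in $u$ and $\bar u$ has integral zero.

Using the center of $\SU(n)$, one sees that a monomial of total degree less than $n$ has the same integral over $\SU(n)$ as over $\U(n)$.

\section{Fourier decay}\label{sec:fourier}

\subsection{Setup and motivation}

In this section $G$ is any compact group with $\zeta:=\zeta_G(2)<\infty$. A \emph{simple weight} is a finite product of continuous functions on $G^r$, each bounded by $1$ in absolute value and depending on at most two coordinates. For a simple weight $\psi$ and a tuple $\rho=(\rho_1,\dots,\rho_m)$ of irreducible unitary representations, put
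\[
\I(\psi,\rho)=\int_{G^r}\psi(g)\prod_{i=1}^m\chi_{\rho_i}(R_i(g))\,dg.
\]

\begin{thm}\label{thm:fourier}
There is $A=A(X)$ such that for all $G$, $\psi$ and $\rho$ as above,
\[
|\I(\psi,\rho)|\le A\,\zeta^A\prod_{i=1}^md_{\rho_i}^{-3}.
\]
\end{thm}

For a surface relator, one integrates out the generators one at a time by Schur orthogonality. If a generator occurs $D$ times, the same step produces a projection onto the invariants in a $D$-fold tensor product, and there is no useful formula for contracting these.

We avoid that calculation. We keep a few blocks and divide the others into $k$ classes. We then select variables that occur only once in the kept blocks, and that each miss an entire class. Every class can now be removed by one application of the Cauchy--Schwarz inequality. What remains is an operator on a tensor product indexed by the vertices of a cube, and we estimate this first.

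\subsection{Projections on a cube}

For each $\omega\in\{0,1\}^k$, let $V_\omega$ be an irreducible unitary representation of $G$ of dimension $d$. For $S\subset\{0,1\}^k$, the \emph{$S$-action} of $G$ on $\bigotimes_\omega V_\omega$ is the diagonal action on the factors in $S$. Let $P_j^0$ and $P_j^1$ be the projections onto the invariants for the faces $\{\omega_j=0\}$ and $\{\omega_j=1\}$. Put $\PP_j=P_j^0P_j^1$.

\begin{lem}\label{lem:cube}
We have $\|\PP_1\PP_2\cdots\PP_k\|\le k\,\zeta^{1/2}\,d^{-1/6^k}$.
\end{lem}

\begin{proof}
We may assume $d\ge2$. For $1\le j\le k$ put
\[
S_j=\{\omega:\omega_1=\dots=\omega_j=0\},\qquad B_j=d^{\,6^{j-1-k}}.
\]
Let $E_j$ be the projection onto the sum of the isotypic subspaces, for the $S_j$-action, of representations of dimension at most $B_j$. Then $\PP_1(1-E_1)=0$. Also $E_k=0$, since $S_k$ is a single vertex and $B_k<d$. We will show that for $j<k$,
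\begin{equation}\label{eq:step}
\|E_j\PP_{j+1}(1-E_{j+1})\|\le\zeta^{1/2}/B_j.
\end{equation}
Given this, $\epsilon_j=\|\PP_1\cdots\PP_j(1-E_j)\|$ satisfies $\epsilon_1=0$ and $\epsilon_{j+1}\le\epsilon_j+\zeta^{1/2}/B_1$. The resulting bound on $\epsilon_k$ is the lemma.

The projections $E_{j+1}$, $P_{j+1}^0$ and $P_{j+1}^1$ commute. So it is enough to bound $E_jP$ on the range of $1-E_{j+1}$, where $P=P_{j+1}^0$. Write the tensor product as $U\otimes U'\otimes W$. Here $U$ consists of the factors in $S_{j+1}$, and $U'$ of those in $S_j\setminus S_{j+1}$. Decompose $U$ and $U'$ into orthogonal sums of irreducible representations. Both $E_j$ and $P$ preserve each resulting summand $V_\sigma\otimes V_{\sigma'}\otimes W$, and we need only consider summands with $d_\sigma>B_{j+1}=B_j^6$.

On such a summand,
\[
P=\int_G\sigma(h)\otimes1\otimes\pi(h)\,dh,\qquad E_j=\Pi\otimes1,
\]
where $\pi$ is a representation on $W$, and $\Pi$ is a projection commuting with the diagonal action on $V_\sigma\otimes V_{\sigma'}$. By invariance of $P$,
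\[
PE_jP=P(\bar\Pi\otimes1)P,\qquad\bar\Pi=\int_G(\sigma(h)\otimes1)\,\Pi\,(\sigma(h)^{-1}\otimes1)\,dh.
\]
The operator $\bar\Pi$ commutes with $\sigma(G)\otimes1$ and with the diagonal action, hence with $G\times G$. By Schur's lemma it is the scalar $\operatorname{rank}\Pi/(d_\sigma d_{\sigma'})$.

If an irreducible $\xi$ has multiplicity $a$ in $\sigma\otimes\sigma'$, then Frobenius reciprocity gives $ad_\sigma\le d_\xi d_{\sigma'}$ and $ad_{\sigma'}\le d_\xi d_\sigma$. Thus $a\le d_\xi$, and
\[
\operatorname{rank}\Pi\le\sum_{d_\xi\le B_j}d_\xi^2\le\zeta B_j^4.
\]
Therefore $\|E_jP\|^2\le\zeta/B_j^2$ on the summand. This proves \eqref{eq:step}.
\end{proof}

\subsection{Choosing the variables}

Put
\[
s=\sqrt D\ge3,\qquad k=\lceil s\rceil,\qquad t=8(k+1)12^k.
\]
Then $kt\le60^k\le e^{6s}$. By \textbf{S1}, we can cut every block into $kt$ consecutive \emph{segments} of length at least $e^{8s}$.

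Color the blocks independently and uniformly with the colors $0,1,\dots,k$. Consider a position of a block $a$, carrying the generator $x$. For $1\le i\le k$, say that this position is \emph{$i$-free} if $x$ occurs only once in $a$, and no other block containing $x$ has color $0$ or $i$. Say that $a$ is \emph{good} if it has color $0$ and, for every $j$, its $j$th segment contains an $i$-free position with $i\equiv j\pmod k$.

\begin{lem}\label{lem:good}
Every block is good with probability at least $1/(2(k+1))$.
\end{lem}

\begin{proof}
Fix a segment of $a$. We select $\lceil e^{6s}\rceil$ of its positions, so that each carries a generator occurring only once in $a$, and no other block contains two of these generators. This can be done greedily. By \textbf{S3}, at most $D$ positions are excluded at the start. By \textbf{S2} and \textbf{S3}, each choice uses up at most $D^2$ positions. Finally, $D+D^2\lceil e^{6s}\rceil\le e^{8s}$.

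For the required $i$, each selected position is $i$-free with probability at least $(1-\frac2{k+1})^D\ge e^{-4s}$. These events depend on disjoint sets of blocks, so they are independent. The segment therefore fails with probability at most $\exp(-e^{2s})$. Some segment of $a$ fails with probability at most $\exp(6s-e^{2s})\le\frac12$. This event is independent of the color of $a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fourier}}

For a block $a$ of $R_i$, let $u_a$ be the word that it spells, and put $\rho_a=\rho_i$ and $d_a=d_{\rho_i}$. Expanding each trace at the boundaries between blocks writes $\I(\psi,\rho)$ as a sum of $\prod_ad_a$ integrals of the form
\[
I=\int_{G^r}\psi(g)\prod_af_a(g)\,dg,
\]
where $f_a(g)$ is a matrix entry of $\rho_a(u_a(g))$. In particular $|f_a|\le1$. Let $\delta_a\le1$ be the norm in Lemma \ref{lem:cube}, where $V_\omega$ is $\rho_a$ or $\overline{\rho_a}$ according as $|\omega|=\sum_j\omega_j$ is even or odd. We claim that for every coloring,
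\begin{equation}\label{eq:coloring}
|I|\le\prod_{a\text{ good}}\delta_a^{\,t/2^k}.
\end{equation}

In each segment of each good block, choose one $i$-free position as in the definition, and call its generator a \emph{variable of type $i$}. A variable of type $i$ occurs exactly once in all the blocks of color $0$, and never in a block of color $i$. Fix the values of the generators that are not variables. Let $y_i$ be the tuple of all variables of type $i$.

The function $f_a$ is now constant if $a$ has color $0$ and is not good. It is independent of $y_i$ if $a$ has color $i\geq1$. Since $k\ge3$, each factor of $\psi$ is also independent of some $y_i$. So the integrand has the form
\[
f\cdot F_1\cdots F_k,\qquad f=\prod_{a\text{ good}}f_a,
\]
where $|F_i|\le1$ and $F_i$ does not depend on $y_i$.

Apply the Cauchy--Schwarz inequality $k$ times, as in \cite{BNS}. The $i$th application duplicates $y_i$ and removes $F_i$ with all its copies. This gives
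\begin{equation}\label{eq:box}
\Big|\int fF_1\cdots F_k\Big|^{2^k}\le\int\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f(y_1^{\omega_1},\dots,y_k^{\omega_k}),
\end{equation}
where $\mathcal C$ is complex conjugation and the $y_i^0,y_i^1$ are independent copies of $y_i$.

Different good blocks contain different variables, so the right side of \eqref{eq:box} is a product over good blocks. After replacing some variables by their inverses, a good block spells $c_0x_1c_1x_2\cdots x_{kt}c_{kt}$. Here the $c_j$ are constants and the types of the $x_j$ run through $1,\dots,k$ a total of $t$ times. On $\bigotimes_\omega V_\omega$, integrating over the two copies of a variable of type $i$ produces $\PP_i$. A constant $c$ acts diagonally on all factors, by a unitary $\tilde c$ with $\PP_i\tilde c=\PP_i$. The factor belonging to $a$ is therefore a matrix entry of $\tilde c_0(\PP_1\cdots\PP_k)^t$, and has absolute value at most $\delta_a^t$. Integrating over the fixed generators proves \eqref{eq:coloring}.

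The left side of \eqref{eq:coloring} does not depend on the coloring. Take the geometric mean over all colorings. Since $\delta_a\le1$ and $t/(2^{k+1}(k+1))=4\cdot6^k$, Lemmas \ref{lem:good} and \ref{lem:cube} give
\[
|I|\le\prod_a\delta_a^{\,4\cdot6^k}\le\prod_a\Big((k\zeta^{1/2})^{4\cdot6^k}d_a^{-4}\Big).
\]
There are $\prod_ad_a$ such integrals, and each relator has at least one block. The theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:volume}}

Let $\psi$ be a simple weight. Push $\psi(g)\,dg$ forward to $G^m$ under $(R_1,\dots,R_m)$, and average the result over conjugation by $G^m$. This gives a central measure whose character expansion is
\[
\sum_\rho\I(\psi,\rho)\prod_i\overline{\chi_{\rho_i}}.
\]
By Theorem \ref{thm:fourier} the series converges absolutely and uniformly, so the measure has a continuous density. The sets $B_\epsilon$ are conjugation invariant. Hence the integrals of $\psi$ against the measures in \eqref{eq:measure} converge to the value of that density at the identity.

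Taking $\psi=1$ shows that the total masses converge. Simple weights span a dense subspace of $C(G^r)$, so the weak limit exists. It is supported on flat labelings, and
\begin{equation}\label{eq:expansion}
\int\psi\,d\m_G=\sum_\rho\Big(\prod_id_{\rho_i}\Big)\I(\psi,\rho).
\end{equation}
The trivial tuple contributes $\int\psi\,dg$. By Theorem \ref{thm:fourier}, the others contribute at most $A\zeta^A(\zeta^m-1)$ in total. After increasing $A$ we obtain
\begin{equation}\label{eq:close}
\Big|\int\psi\,d\m_G-\int\psi\,dg\Big|\le A\zeta^A(\zeta-1).
\end{equation}
The case $\psi=1$ completes the proof. \qed

\section{Combinatorial integration}\label{sec:integration}

\subsection{Truncation}

From now on $\m_n=\m_{\SU(n)}$ and $n\ge3$. Let $w=(w_1,\dots,w_b)$ be a tuple of non-empty cyclically reduced words. Put
\[
\Delta_{k,\ell}(h)=\sum_{\mu\vdash k,\,\nu\vdash\ell}s_{\mu,\nu}(\id)\,s_{\mu,\nu}(h).
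\]
For $\kappa=(k_i,\ell_i)_{i=1}^m$, define
\[
\J_n(w,\kappa)=\int_{\U(n)^r}\prod_{j=1}^b\Tr(w_j(g))\prod_{i=1}^m\Delta_{k_i,\ell_i}(R_i(g))\,dg.
\]

\begin{prop}\label{prop:truncation}
Suppose $\sum_j|w_j|\le q$ and $K\ge1$. Put $N=q+K\sum_i|R_i|$. For $n\ge16N^4$,
\[
\int\prod_j\Tr(w_j(g))\,d\m_n=\sum_{\kappa:\ k_i+\ell_i\le K\ \forall i}\J_n(w,\kappa)+O\big(n^{q-K/4}\big),
\]
with an implied constant depending only on $X$. In this range, the sum on the right is a rational function of $n$ whose denominator divides $\prod_{|c|<N}(n+c)^N$.
\end{prop}

\begin{proof}
The product of traces is a sum of at most $n^q$ monomials in matrix entries and their conjugates. Each monomial is a simple weight, so \eqref{eq:expansion} applies to it. Consider the tuples $\rho$ in which some $\rho_i$ does not have level at most $K$. By Theorem \ref{thm:fourier}, Lemma \ref{lem:dimension} and \S\ref{sub:zeta}, their total contribution is
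\[
\ll n^q\,n^{-K/4}\,\zeta_{\SU(n)}(1)^m\ll n^{q-K/4}.
\]

By \S\ref{sub:reps}, each remaining integrand is a linear combination of products of traces of words of total length at most $N$. The coefficients are polynomials in $n$. Since $N<n$, we can integrate over $\U(n)^r$ in place of $\SU(n)^r$. The statement about denominators then follows from \S\ref{sub:wg}.
\end{proof}

\subsection{The projection onto traceless tensors}

An endomorphism of $\mathcal T^{k,\ell}$ has $k+\ell$ indices of each sign, so the tensors $\delta_\pi$ of \S\ref{sub:wg} can be viewed as endomorphisms. A matching $\pi$ either is an element of $S_k\times S_\ell$, or joins two input indices. In the second case we call it \emph{degenerate}. For related expansions of $\q$ see \cite{Ma2,Da}.

\begin{lem}\label{lem:projection}
For fixed $k,\ell$ and large $n$, we have $\q=\sum_\pi z(\pi)\delta_\pi$ with $z(\pi)\ll n^{-\dist(\pi,\id)}$. Consequently $\Tr(\q\alpha^{-1})\ll n^{\mathrm{cyc}(\alpha)}$ for $\alpha\in S_k\times S_\ell$, where $\mathrm{cyc}(\alpha)$ is the number of cycles.
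\end{lem}

\begin{proof}
Let $H=\sum c^*c$, summed over the contractions $c$. Then $1-\q$ is the projection onto the range of $H$, so it is a polynomial in $H$ without constant term. Hence it lies in the span $\mathcal D$ of the $\delta_\pi$ with $\pi$ degenerate. Each of these $\delta_\pi$ factors through a contraction, so $\delta_\pi\q=0$. It follows that $\q\perp\mathcal D$ for the Hilbert--Schmidt inner product. Thus $1-\q$ is the orthogonal projection of $1=\delta_{\id}$ onto $\mathcal D$.

By \eqref{eq:gram}, the Gram matrix of the degenerate matchings is $n^{k+\ell}M$, where $M(\pi,\pi')=n^{-\dist(\pi,\pi')}$. By the triangle inequality, the $(\pi,\pi')$ entry of $(M-1)^j$ is at most $C^jn^{-\max(j,\dist(\pi,\pi'))}$, where $C=(k+\ell)!$. The Neumann series therefore gives $M^{-1}(\pi,\pi')\ll n^{-\dist(\pi,\pi')}$. So for degenerate $\pi$,
\[
z(\pi)=-\sum_{\pi'\text{ degenerate}}M^{-1}(\pi,\pi')\,n^{-\dist(\pi',\id)}\ll n^{-\dist(\pi,\id)}.
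\]
The only other non-zero coefficient is $z(\id)=1$. Finally,
\[
\Tr(\q\alpha^{-1})=\sum_\pi z(\pi)\,n^{k+\ell-\dist(\pi,\alpha)}\ll n^{k+\ell-\dist(\id,\alpha)}=n^{\mathrm{cyc}(\alpha)}.\qedhere
\]
\end{proof}

\subsection{A bound in terms of surfaces}

Fix $w$ and $\kappa$. Given permutations $\alpha_i\in S_{k_i}\times S_{\ell_i}$, form a collection of oriented polygons as follows.
\begin{itemize}
\item For each $j$ there is a \emph{$w$-polygon} whose boundary spells $w_j$.
\item For each cycle of $\alpha_i$, of length $e$ say, there is a \emph{relator polygon}. It spells $R_i^e$ if the cycle belongs to $S_{k_i}$, and $R_i^{-e}$ if it belongs to $S_{\ell_i}$.
\end{itemize}
Every side of a relator polygon comes from a position of $X$. A \emph{gluing} pairs each side labeled $x$ with a side labeled $x^{-1}$, for every generator $x$. It produces a closed oriented surface, possibly disconnected. The gluing is \emph{reduced} if it never pairs two sides that come from the same position.

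Let $\Sigma$ be the result of deleting the interiors of the $w$-polygons. Then $\chi(\Sigma)=V-E+F$, where $V$ and $E$ count vertices and edges, and $F=\sum_i\mathrm{cyc}(\alpha_i)$ counts relator polygons.

\begin{prop}\label{prop:surfaces}
As $n\to\infty$, we have $\J_n(w,\kappa)\ll_{w,\kappa}n^{\max\chi(\Sigma)}$, where the maximum is over all $(\alpha_i)$ and all reduced gluings. If there is no reduced gluing, then $\J_n(w,\kappa)=0$ for large $n$.
\end{prop}

\begin{proof}
By \S\ref{sub:reps} and orthogonality of the characters of $S_k\times S_\ell$,
\[
\Delta_{k,\ell}(h)=\frac1{k!\,\ell!}\sum_{\alpha\in S_k\times S_\ell}\Tr(\q\alpha^{-1})\,\Tr(\alpha\q h).
\]
Apply this to each relator, and fix the $\alpha_i$. By Lemma \ref{lem:projection}, the product of the factors $\Tr(\q\alpha_i^{-1})$ is $O(n^F)$. Let $h_1,\dots,h_L$ be the values of the letters of $R_i$. Since $\q$ commutes with $\U(n)$ and with $\alpha_i$,
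\begin{equation}\label{eq:inserted}
\Tr(\alpha_i\q R_i(g))=\Tr(\alpha_i\q h_1\q h_2\cdots\q h_L).
\end{equation}
In this cyclic product every $h_j$ has a factor $\q$ on each side.

Expand \eqref{eq:inserted} and the traces $\Tr(w_j(g))$ in coordinates. There is one matrix entry for each side of each polygon. It is an entry of $g_x$ if the side is labeled $x$, and of $\overline{g_x}$ if it is labeled $x^{-1}$. We regard the row and column indices of this entry as the two \emph{ends} of the side. Integrate over each generator by \eqref{eq:wg}. This gives a sum over pairs of gluings $(\sigma,\sigma')$, where $\sigma$ matches row ends and $\sigma'$ matches column ends.

\emph{Only reduced $\sigma$ contribute.} Suppose $\sigma$ pairs two sides from the same position. Their row ends are a vector index and a dual index of the same factor $h_j$. They are either both inputs or both outputs of an adjacent factor $\q$. Summing over their common value contracts $\q$, and gives zero. This is the forbidden matchings argument of \cite{Ma2}.

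Now fix $(\sigma,\sigma')$ with $\sigma$ reduced, and expand every $\q$ by Lemma \ref{lem:projection}. There are $2E$ sides and $4E$ ends. Each term involves the following four matchings of the ends.
\begin{itemize}
\item The matching $\beta$ uses $\sigma$ on row ends and $\sigma'$ on column ends.
\item The matching $\beta_0$ uses $\sigma$ on both.
\item The matching $\pi$ is given by the chosen terms in the expansions of the $\q$'s, together with the $\alpha_i$ and the corners of the $w$-polygons.
\item The matching $\pi_0$ is obtained in the same way, with every $\q$ replaced by the identity. It joins the two ends at each corner of each polygon.
\end{itemize}
The Weingarten factors have product $O(n^{-E-\dist(\beta_0,\beta)})$. By \eqref{eq:gram}, the sum over all indices equals $n^{2E-\dist(\beta,\pi)}$. The coefficients from the $\q$'s have product $O(n^{-\dist(\pi,\pi_0)})$. By the triangle inequality, the whole term is
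\[
\ll n^{F+E-\dist(\beta_0,\beta)-\dist(\beta,\pi)-\dist(\pi,\pi_0)}\le n^{F+E-\dist(\beta_0,\pi_0)}.
\]
The loops formed by $\beta_0$ and $\pi_0$ are the vertices of the surface glued by $\sigma$. Hence $V=2E-\dist(\beta_0,\pi_0)$, and the last exponent is $V-E+F$. The number of terms does not depend on $n$.
\end{proof}

\section{Topology}\label{sec:topology}

\begin{prop}\label{prop:chi}
Let $\Sigma$ come from a reduced gluing.
\begin{enumerate}
\item If $b=1$ and $w_1$ represents a conjugate of $\gamma$, then $\chi(\Sigma)\le1-2\cl(\gamma)$. In particular, there is no reduced gluing when $\cl(\gamma)=\infty$.
\item If no $w_j$ is trivial in $\Gamma$, then $\chi(\Sigma)\le0$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider a component $S$ of the closed glued surface. Since all the boundary words are cyclically reduced, every vertex has degree at least two.

Suppose first that $S$ contains no $w$-polygon. Take a run of consecutive sides of a polygon whose intermediate corners lie at vertices of degree two. It is glued to another run of consecutive sides, and paired sides come from different positions. By Lemma \ref{lem:piece}, the run has length at most $3D$. Every polygon has at least $e^{15\sqrt D}>18D$ sides, so it has at least six corners at vertices of degree three or more. Therefore
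\[
\chi(S)=\sum_{\text{polygons}}\Big(1-\sum_{\text{corners}}\Big(\frac12-\frac1{\deg}\Big)\Big)\le0.
\]

Suppose next that $S$ has genus $h$ and contains exactly one $w$-polygon, spelling $w_j$. The corresponding component of $\Sigma$ has Euler characteristic $1-2h$. Powers of relators are null-homotopic in $X$, so the edge labels extend to a map from this component to $X$. Hence $w_j$ is a product of $h$ commutators in $\Gamma$. Together with the previous paragraph, this proves (1). It also shows that $h\ge1$ if $w_j$ is non-trivial in $\Gamma$.

Finally, if $S$ contains at least two $w$-polygons, the corresponding component of $\Sigma$ has Euler characteristic at most $0$. This proves (2).
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

Let $w_1$ be a cyclically reduced word representing a conjugate of $\gamma$. By Propositions \ref{prop:surfaces} and \ref{prop:chi}, for each $\kappa$ we have
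\begin{equation}\label{eq:termbound}
\J_n((w_1),\kappa)\ll n^{1-2\cl(\gamma)},\qquad\J_n((w_1,w_1^{-1}),\kappa)\ll1.
\end{equation}
When $\cl(\gamma)=\infty$, the first quantity vanishes for large $n$. Apply Proposition \ref{prop:truncation} with $K$ fixed and so large that its error term is smaller than the required bound. Only finitely many $\kappa$ occur. Dividing by $Z_{\SU(n)}\to1$ proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:strong}}

For $y=\sum_\gamma y(\gamma)\gamma\in\C[\Gamma]$, put
\[
\Theta_n(y)=\int\big(\Tr\,\phi_g(y)-n\tau(y)\big)\,d\m_n=\sum_{\gamma\ne\id}y(\gamma)\int\Tr\,\phi_g(\gamma)\,d\m_n.
\]
We first make the estimate $\Theta_n(y)=O_y(1/n)$ uniform, following \cite{CGTvH,MPvH}.

\begin{lem}\label{lem:polynomial}
Let $q\ge1$. Suppose $y$ is supported on elements of word length at most $q$, that $\sum_\gamma|y(\gamma)|\le3^q$, and that $y$ has norm at most $1$ in every unitary representation of $\Gamma$. Then $|\Theta_n(y)|\le Cq^{16}/n$ for all $n\ge3$, where $C$ depends only on $X$.
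\end{lem}

\begin{proof}
All implied constants in this proof depend only on $X$. The norm hypothesis gives
\begin{equation}\label{eq:apriori}
|\Theta_n(y)|\le2nZ_{\SU(n)}\ll n.
\end{equation}
Apply Proposition \ref{prop:truncation}, with $K=12q$, to a cyclically reduced conjugate of each non-identity element in the support of $y$. Here $N\ll q$. Put $n_1=16N^4$. For $n\ge n_1$ the errors add up to $O(3^qn^{-2q})$, so
\[
\Theta_n(y)=\Psi(n)+O(1/n),
\]
where $\Psi$ is rational with denominator dividing $\prod_{|c|<N}(n+c)^N$. By \eqref{eq:termbound}, $\Psi(n)\to0$ as $n\to\infty$. Thus, in the variable $t=1/n$,
\[
\Psi=\frac{P(t)}{Q(t)},\qquad Q(t)=\prod_{0<c<N}(1-c^2t^2)^N,
\]
where $P$ is a polynomial with $P(0)=0$ and $\deg P<2N^2$. On $[0,1/n_1]$ we have $\frac12\le Q\le1$.

Put $S(t)=tP(t)$, and let $\|\cdot\|$ be the supremum norm on $[0,1/n_1]$. By \eqref{eq:apriori}, $S(1/n)\ll1$ for every integer $n\ge n_1$. Every point of the interval is within $n_1^{-2}$ of such a point $1/n$. Markov's inequality says that a polynomial $S$ of degree at most $2N^2$ satisfies
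\[
\|S'\|\le2(2N^2)^2n_1\|S\|=\tfrac12n_1^2\|S\|.
\]
It follows that $\|S\|\le O(1)+\frac12\|S\|$, so $\|S\|\ll1$. Applying Markov's inequality twice gives $\|S''\|\ll n_1^4\ll q^{16}$.

Since $S(0)=S'(0)=0$, we obtain $S(t)\ll q^{16}t^2$. Hence $\Psi(n)\ll q^{16}/n$ for $n\ge n_1$. For $n<n_1$, the bound \eqref{eq:apriori} gives $\Theta_n(y)\ll n_1^2/n\ll q^8/n$.
\end{proof}

We now prove the theorem. Replacing $z$ by a multiple of $z^*z$, we may assume that $z$ is self-adjoint and $\sum_\gamma|z(\gamma)|\le1$. Let $T_j$ be the $j$th Chebyshev polynomial. The element $T_j(z)$ has norm at most $1$ in every unitary representation. It is supported on elements of length $O_z(j)$. The recursion $T_{j+1}(z)=2zT_j(z)-T_{j-1}(z)$ shows that its coefficients have absolute sum at most $3^j$. Lemma \ref{lem:polynomial} therefore gives
\[
\Theta_n(T_j(z))\ll_zj^{16}/n.
\]

Given $\epsilon>0$, choose a smooth function $f\ge0$ on $\mathbf R$ that vanishes for $|u|\le\|\lambda(z)\|$ and equals $1$ for $|u|\ge\|\lambda(z)\|+\epsilon$. On $[-1,1]$ write $f=\sum_jc_jT_j$. The coefficients $c_j$ decay faster than every power of $j$. Since $f(\lambda(z))=0$, we have $\sum_jc_j\tau(T_j(z))=0$. Hence
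\[
\mathbb P\big(\|\phi_n(z)\|\ge\|\lambda(z)\|+\epsilon\big)\le\E\big[\Tr f(\phi_n(z))\big]=\frac1{Z_{\SU(n)}}\sum_jc_j\Theta_n(T_j(z))\ll_{z,\epsilon}\frac1n.
\]

For the lower bound, Theorem \ref{thm:main} shows that for each fixed $p$,
\[
\|\phi_n(z)\|^{2p}\ge\tfrac1n\Tr\,\phi_n(z^{2p})\longrightarrow\tau(z^{2p})
\]
in probability. The trace $\tau$ is faithful on the reduced $C^*$-algebra, so $\tau(z^{2p})^{1/2p}\to\|\lambda(z)\|$ as $p\to\infty$. This completes the proof. \qed

\subsection{Proof of Corollary \ref{cor:finite}}

The count in (1) follows from Theorem \ref{thm:volume} and \S\ref{sub:zeta}. By \textbf{S1} and \textbf{S2} there are at least two generators $x,x'$. Let $\psi(g)$ be the indicator of the event that $g_x$ and $g_{x'}$ fail to generate $G$. This is a simple weight. By the theorem of Dixon, Kantor--Lubotzky and Liebeck--Shalev \cite{LS95}, two random elements generate a finite simple group with probability tending to one, so $\int\psi\,dg\to0$. Then \eqref{eq:close} gives $\int\psi\,d\m_G\to0$, which proves (1).

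For (2), put $\delta=(r-m)(n^2-1)$. The variety is a fiber of a morphism $\mathrm{SL}_n^r\to\mathrm{SL}_n^m$, so each of its components has dimension at least $\delta$. By Theorem \ref{thm:volume} and \S\ref{sub:zeta}, it has $(1+o(1))q^\delta$ points over $\mathbb F_q$ as $q\to\infty$. In each positive characteristic, the Lang--Weil estimate now shows that there is exactly one geometric component, of dimension $\delta$. The number and dimensions of the geometric components in characteristic zero agree with those in all large characteristics. This proves (2). \qed

\end{document}
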